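# Limits of closed surfaces under a Morse index bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study closed Riemannian 2-manifolds on which the operator $-\Delta+\beta K+\Lambda$, with $\beta>1/4$, has a bounded number of negative eigenvalues. Minimal surfaces of bounded Morse index in 3-manifolds with a lower scalar curvature bound are examples. We bound the genus linearly by the index, prove Gromov–Hausdorff precompactness, and describe the limits as finite unions of surfaces and intervals. For index zero and $\Lambda=0$ we determine the closure exactly. This extends work of Xu and carries a method of Dott from bounded total curvature to bounded index.

## 1 Introduction

Schoen–Yau [SY79] and Fischer-Colbrie–Schoen [FS80] discovered that the scalar curvature of a 3-manifold restricts the intrinsic geometry of its stable minimal surfaces. The restriction is spectral. Throughout, surfaces are connected and orientable, and $\beta>1/4$ and $\Lambda\in\mathbb R$ are fixed. On a closed Riemannian 2-manifold $\Sigma$ with Gaussian curvature $K$, put
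$$Q(\varphi)=\int_\Sigma |\nabla\varphi|^2+(\beta K+\Lambda)\varphi^2 .$$
Let $\operatorname{ind}(\Sigma)$ be the largest dimension of a space on which $Q$ is negative definite.

Suppose that $\Sigma$ is a two-sided minimal surface in a 3-manifold of scalar curvature at least $-2\Lambda$. The Gauss equation gives $\operatorname{Ric}(\nu,\nu)+|\mathrm{II}|^2\ge -K-\Lambda$. So for $\beta=1$, the number $\operatorname{ind}(\Sigma)$ is at most the Morse index of $\Sigma$.

This suggests a question. Given $k\in\mathbb N_0$ and $A\ge0$, let $\mathcal S(k,A)$ consist of the closed Riemannian 2-manifolds with the following two properties:

1. $\operatorname{ind}(\Sigma)\le k$.
2. $\Lambda\cdot\operatorname{area}(\Sigma)\le A$. This condition is void if $\Lambda\le 0$.

Is the topology bounded in this class? Is the class precompact under a diameter bound, and what are its limits?

Inside a fixed 3-manifold, the degeneration of minimal surfaces of bounded index was described by Chodosh, Ketover and Maximo [CKM17]. A conjecture of Marques, Neves and Schoen predicts that in positive Ricci curvature the index bounds the first Betti number linearly (cf. [Nev14]). It was verified for special ambient spaces [Ros06, ACS18], and Song proved a linear bound with an additional area factor [Son23]. These results use much more about the ambient space than its scalar curvature.

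For the intrinsic question, Xu proved precompactness and uniform bi-Hölder bounds when $k=0$, $\Lambda\le0$ and the area is bounded from below [Xu22]. To our knowledge, precompactness for $k\ge1$ has been open, and so has the description of the limits, even for $k=0$.

If one bounds $\int|K|$ instead of the index, the limits were described by Shioya [Shi99] and, under a contractibility bound, by Dott [Dot25]. Dott first upgrades Gromov–Hausdorff convergence to uniform convergence away from the singular points. He then surrounds each singular point by curves of controlled rotation and computes its cost from the Gauss–Bonnet formula. His theorem does not apply here, since $\int|K|$ is unbounded even for $k=0$ (cf. [MS15]). We show that his strategy does apply, with the cost paid in negative eigenvalues.

Our first result settles the topological part of the question.

**Theorem 1.1.** There is $C=C(\beta)$ such that every $\Sigma\in\mathcal S(k,A)$ has genus at most $C(k+1+A)$. In particular, there is a universal constant $C$ such that every closed two-sided minimal surface in a 3-manifold of nonnegative scalar curvature satisfies
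$$\text{genus}\le C\,(1+\text{Morse index}).$$

In positive Ricci curvature the Morse index of such a surface is at least one, so this contains the three-dimensional case of the conjecture above. We recall a recent announcement of that case by Chodosh and Gianocca. We could not check this reference and claim no priority for that case.

The number $1/4$ cannot be lowered. For $\beta<1/4$ and $\Lambda=0$, the hyperbolic surfaces of Hide and Magee [HM23] have index one and unbounded genus.

To describe the limits we need rough conformal factors. Let $(T,b)$ be a closed Riemannian 2-manifold. We call a function $w$ on $T$ *admissible* if $w=f-h$, where $h\in W^{1,2}(T)$ and $\Delta f$ is a finite signed measure such that
$$\theta_T(p):=2\pi+\Delta f(\{p\})>0\qquad\text{for all }p\in T.$$
The number $\theta_T(p)$ is the *total angle* at $p$. It does not depend on the decomposition, because a measure in $W^{-1,2}$ has no atoms.

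By Section 2.3, $e^{2w}b$ defines a length metric on $T$. We call the resulting space an *admissible surface*. Its area is $e^{2w}dA_b$ and its curvature is the distribution $K_b-\Delta w$. Hence $Q$ is defined on smooth functions. For a finite set $F$, let $\operatorname{ind}(T\setminus F)$ be the index of $Q$ on the functions that vanish near $F$.

A *configuration* is a connected length space $X$ obtained from finitely many admissible surfaces and compact intervals by identifying finitely many points. A single point is allowed. For $p\in X$, let $\deg(p)$ be the number of local branches of $X$ at $p$. Let $\theta(p)$ be the sum of the total angles of the two-dimensional branches.

Our main result is the following.

**Theorem 1.2.** Every sequence in $\mathcal S(k,A)$ of bounded diameter has a subsequence $\Sigma_n$ that Gromov–Hausdorff converges to a configuration $X$. Let $T_1,\dots,T_N$ be the surfaces in $X$. There are a finite set $F\subset X$, containing all gluing points and endpoints, and integers $\gamma(p)\ge0$ for $p\in F$, with these properties:

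1. The convergence is uniform on compact subsets of $\bigcup T_i\setminus F$, and $\operatorname{area}(\Sigma_n)\to\sum\operatorname{area}(T_i)$.
2. Topologically, $\Sigma_n$ arises from $X$ by replacing each interval with a tube, and each $p\in F$ with a surface of genus $\gamma(p)$ having $\deg(p)$ boundary circles.
3. With $\kappa(p):=\theta(p)+2\pi(\deg(p)+2\gamma(p)-2)$, we have
$$\sum_{i=1}^N\operatorname{ind}(T_i\setminus F)+\#\{p\in F:\kappa(p)>0\}\le k,\qquad \sum_{p\in F}\max\{\kappa(p),0\}\le C(\beta)(k+1+A).$$

For instance, take minimal surfaces of bounded index in arbitrary 3-manifolds of nonnegative scalar curvature, and rescale them to intrinsic diameter one. They form a precompact family.

**Corollary 1.3.** Let $\Sigma_n\in\mathcal S(k,A)$ converge to a compact space $X$.

1. If $X$ is a closed Riemannian 2-manifold, then $\operatorname{ind}(X)\le k$.
2. If $k=0$, then $X$ is a point, an interval, a circle or an admissible surface. In the last case the convergence is uniform. In particular, $\Sigma_n$ is then homeomorphic to $X$ for large $n$.

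We also obtain a converse in the basic case. We do not prove one for $k\ge1$.

**Theorem 1.4.** Let $\Lambda=0$. A compact metric space is a limit of surfaces of index zero if and only if it is a point, an interval, a circle, a flat torus, or an admissible sphere on which $Q\ge0$.

### 1.1 Organization

Section 2 collects analytic tools and defines the metric of an admissible surface. Section 3 converts the index bound into a weak curvature bound and proves Theorem 1.1. Section 4 provides local uniform estimates. Theorem 1.2 and Corollary 1.3 are proved in Section 5, and Theorem 1.4 in Section 6.

## 2 Preliminaries

### 2.1 Convergence of metric spaces

As in [Dot25], spaces $\Sigma_n$ converge *uniformly* to $X$ *on* a subset $U\subset X$ if there are topological embeddings $U\to\Sigma_n$ whose distortion tends to zero. The convergence is *uniform* if this holds with homeomorphisms $X\to\Sigma_n$.

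### 2.2 Three analytic tools

The first tool is a decomposition theorem of Grigor'yan, Netrusov and Yau.

**Theorem 2.1** (cf. [GNY04, Theorem 1.1]). Let $Y$ be a compact metric space in which every ball is covered by $N$ balls of half the radius. Let $\mu$ be a finite non-atomic measure on $Y$. For every $j\ge 1$ there are $j$ annuli $\{r_i\le d(y_i,\cdot)<R_i\}$, each of measure at least $c(N)\mu(Y)/j$, such that the enlarged annuli $\{r_i/2\le d(y_i,\cdot)<2R_i\}$ are disjoint.

The second is the *Brezis–Merle inequality* [BM91]. Let $u$ be the potential of a measure $\mu$ in the unit disc $\mathbb D$, with zero boundary values. If $\sigma|\mu|(\mathbb D)\le4\pi-\delta$, then $\int_{\mathbb D} e^{\sigma|u|}\le C(\delta)$.

The third is *Trudinger's inequality*. On a disc, a bound on $\int|\nabla h|^2$ bounds $\int e^{\sigma|h-\bar h|}$ for every $\sigma$, where $\bar h$ is the mean of $h$.

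### 2.3 Rough conformal factors

The next lemma is a variant of Reshetnyak's convergence theorem (cf. [Res93]) and of the compactness results for Sobolev conformal factors in [ACT21]. We include a proof.

**Lemma 2.2.** Let $(U,b)$ be a compact Riemannian surface, possibly with boundary, with distance $d$. Let $\sigma>2$, $\alpha=1-2/\sigma$ and $2-\alpha<q<2$. Let $\mathcal W$ be a set of smooth functions on $U$ for which $\|w\|_{W^{1,q}}$ and $\int e^{\sigma w}$ are bounded. Write $d_w$ for the length metric of $e^{2w}b$. Uniformly in $w,w'\in\mathcal W$:

1. $d_w\le Cd^\alpha$.
2. For every $\delta>0$ there is $c>0$ such that $d(x,y)\ge\delta$ implies $d_w(x,y)\ge c$.
3. Both $\sup|d_w-d_{w'}|$ and $\|e^{2w}-e^{2w'}\|_{L^1}$ tend to zero with $\|w-w'\|_{L^1}$.

*Proof.* The gradient of $d_w(x,\cdot)$ is at most $e^w$, so 1) is Morrey's inequality.

Let $z$ be $w$ or $w-w'$, and let $N>0$. Let $E$ be the set of points $x$ with $\int_{B_r(x)}|\nabla z|^q>Nr^\alpha$ for some $r\le1$. By the $5r$-covering lemma, $E$ is covered by open balls whose radii satisfy $\sum r_i^\alpha\le C/N$. For $x\notin E$ and $0<\rho<1$, the Poincaré inequality on dyadic balls gives
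$$|z(x)|\le C\rho^{-2}\|z\|_{L^1}+CN^{1/q}\rho^{(q-2+\alpha)/q}.\tag{2.1}$$

For 2), take $z=w$, and take $N$ so large that the diameters of the balls sum to less than $\delta/2$. A path from $x$ to $y$ then has length at least $\delta/2$ outside the balls. There $w$ is bounded from below by (2.1).

For 3), fix $\eta>0$. Choose $N$ large, then $\rho$ small, and finally $\|w-w'\|_{L^1}$ small. By (2.1), the compact set $\{|w-w'|\ge\eta\}$ is covered by finitely many balls with $\sum r_i^\alpha\le\eta$. Follow a $d_{w'}$-shortest path. Whenever it reaches one of these balls, jump to its last point in the closed ball. Each ball is used at most once, so 1) gives $d_w\le e^\eta d_{w'}+C\eta$. By symmetry the distances are close. The statement on areas follows from uniform integrability. ∎

Now let $w$ be admissible on $(T,b)$. Then $w\in W^{1,q}$ for all $q<2$. On small discs the positive part of $-\Delta f$ has mass less than $2\pi$. So the inequalities of Section 2.2 give $\int e^{\sigma w}<\infty$ for some $\sigma>2$.

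Let $w_s$ be the heat flow of $w$. By Jensen's inequality, Lemma 2.2 applies to this family. We define
$$d_w:=\lim_{s\to0}d_{w_s}.$$
This is a length metric inducing the topology of $T$. By Lemma 2.2, every other smooth approximation with such bounds has the same limit.

## 3 From the index to the curvature

In this section we prove the following statement, which contains Theorem 1.1.

**Proposition 3.1.** Every $\Sigma\in\mathcal S(k,A)$ carries smooth functions $v$ and $W\ge0$ such that
$$\Delta v+|\nabla v|^2\le\beta K+\Lambda+W,\tag{3.1}$$
$$\operatorname{genus}(\Sigma)+\int W+\int|\nabla v|^2\le C(\beta)(k+1+A).\tag{3.2}$$

It rests on an eigenvalue estimate. Bounds of this shape, with a larger coefficient of the genus, are due to Hassannezhad [Has11]. The value of that coefficient is essential here.

**Lemma 3.2.** Let $W\ge0$ be a smooth function on a closed Riemannian 2-manifold of genus $\gamma$. Suppose that $\int|\nabla\varphi|^2-W\varphi^2$ has index at most $k$. Then for every $\varepsilon>0$,
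$$\int W\le4\pi\left(\tfrac14+\varepsilon\right)\max\{\gamma-1,0\}+C(\varepsilon)(k+1).$$

We first deduce the proposition. The reduction to a nonnegative potential is a smooth version of an idea of Grigor'yan, Nadirashvili and Sire [GNS16].

*Proof of Proposition 3.1.* Let $B$ be the bound in Lemma 3.2 for $\varepsilon=(\beta-\frac14)/2$. We construct $v$ and $W$ satisfying (3.1) and $\int W\le B+1$. If $Q\ge0$, take $W=0$ and let $e^v$ be a first eigenfunction.

Otherwise, for an integer $j\geq 1$, minimize $Q(u)+\frac1{j+1}\int u^{2j+2}$. The minimum is negative. So there is a smooth minimizer $u>0$, and it satisfies
$$\Delta u=(\beta K+\Lambda+u^{2j})u.$$
Thus $v=\log u$ and $W=u^{2j}$ satisfy (3.1). Put $M=\max u$. The maximum principle gives $M^{2j}\le\max(-\beta K-\Lambda)$, so $\limsup_{j\to\infty} M\le1$.

For every $\varphi$ we have
$$Q(u\varphi)=\int u^2|\nabla\varphi|^2-\int u^{2j+2}\varphi^2\le M^2\int|\nabla\varphi|^2-\int u^{2j+2}\varphi^2 .$$
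Hence Lemma 3.2 applies to the potential $M^{-2}u^{2j+2}$. By Hölder's inequality,
$$\int W\le(M^2B)^{j/(j+1)}\operatorname{area}(\Sigma)^{1/(j+1)}.$$
The right side is at most $B+1$ for large $j$.

Integrating (3.1) and using the Gauss–Bonnet formula, we get
$$\int|\nabla v|^2+4\pi\beta(\gamma-1)\le A+B+1 .$$
Since $\frac14+\varepsilon<\beta$, the genus term in $B$ can be absorbed into the left side. This gives (3.2). ∎

*Proof of Lemma 3.2.* The Dirichlet integral and the measure $\mu=W\,dA$ make sense for the whole conformal class. So we may use a metric of constant curvature. Assume first that $\gamma\ge2$ and that the curvature is $-1$.

The bottom of the spectrum of $\mathbb H^2$ is $\frac14$. Hence there are $R=R(\varepsilon)\ge1$ and a smooth radial function $\psi$, supported in the open ball of radius $R$, with $\int\psi^2=1$ and $\int|\nabla\psi|^2\le\frac14+\varepsilon$.

*A local bound.* Let $Y'\subset Y$ be concentric closed balls in $\Sigma$ of radii $3R$ and $4R$. Let $k'$ be the index on functions supported in $Y$. We claim that
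$$\mu(Y')\le C(R)(k'+1).\tag{3.3}$$
By volume comparison, $Y$ has the covering property of Theorem 2.1 with $N=N(R)$, and its balls of radius $r$ have area at most $C(R)r^2$. Apply the theorem to $\mu|_{Y'}$ with $j=k'+1$.

For each annulus take the piecewise linear radial function that equals $1$ on it and vanishes outside its enlargement. Multiply by a cutoff that equals $1$ on $Y'$ and is supported in $Y$. We obtain $k'+1$ functions, no two of which are nonzero at the same point. Each has energy at most $C(R)$ and satisfies $\int\varphi^2d\mu\ge c\,\mu(Y')/(k'+1)$. The form cannot be negative on all of them, and (3.3) follows.

On the round sphere and on flat tori, the same argument works with $Y=Y'=\Sigma$ and absolute constants. This settles the case $\gamma\le1$.

*Averaging.* For $x,y\in\Sigma$, fix a lift $\tilde x\in\mathbb H^2$ and set
$$\psi_x(y)^2=\sum_{\tilde y}\psi\big(d(\tilde x,\tilde y)\big)^2,$$
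where $\tilde y$ runs over the lifts of $y$. The function $\psi_x\geq0$ is Lipschitz and supported in $B_R(x)$. Unfolding and the Cauchy–Schwarz inequality give
$$\int_\Sigma\psi_x(y)^2\,dx=1,\qquad\int_\Sigma|\nabla\psi_x(y)|^2\,dy\le\tfrac14+\varepsilon .$$

Call $x$ *heavy* if $\int\psi_x^2\,d\mu>\frac14+\varepsilon$. The form is then negative on $\psi_x$. So a maximal $2R$-separated set of heavy points $x_1,\dots,x_l$ has $l\le k$. Every heavy $x$ lies within $2R$ of some $x_i$, so $\psi_x$ is supported in $\bigcup B_{3R}(x_i)$. Splitting the outer integral into heavy and other points, we get
$$\mu(\Sigma)=\int_\Sigma\Big(\int\psi_x^2\,d\mu\Big)dx\le4\pi(\gamma-1)\left(\tfrac14+\varepsilon\right)+\sum_{i=1}^l\mu\big(B_{3R}(x_i)\big).$$

By volume comparison, each closed ball of radius $4R$ about an $x_i$ meets at most $C(R)$ of the others. So these balls split into $C(R)+1$ disjoint families, and their indices sum to at most $(C(R)+1)k$. Now (3.3) bounds the last sum by $C(\varepsilon)k$. ∎

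We record two consequences of Proposition 3.1. Multiplying (3.1) by $\varphi^2$ and integrating by parts gives
$$Q(\varphi)\ge-\int W\varphi^2.\tag{3.4}$$

Next, put $h=v/\beta$ and $m=K-\Delta h$. Then $\beta m\ge-W-\Lambda$ and $\int m\le4\pi$. Therefore
$$K=m+\Delta h,\qquad\int|m|+\int|\nabla h|^2\le C(\beta)(k+1+A).\tag{3.5}$$
This is our substitute for a bound on the total absolute curvature.

## 4 Local uniform estimates

Let $(\Sigma_n,g_n)\in\mathcal S(k,A)$ have bounded diameter, and let $W_n,m_n,h_n$ be as above. We pass to subsequences freely. Constants may depend on the sequence but not on $n$. By Theorem 1.1 we may assume that the genus is constant.

### 4.1 Background metrics

A *background* is a sequence of smooth metrics $b_n$ conformal to $g_n$, together with a decomposition of $\Sigma_n$ into a non-empty compact *core* and a fixed number of *necks*. We require two things:

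- Each neck is $b_n$-isometric to a flat cylinder $[0,L_n]\times\mathbb S^1$, where $L_n\to\infty$.
- For every $R$, the $R$-neighbourhoods of the cores converge smoothly.

So each component of the core has a complete limit surface with finitely many cylindrical ends. The curvature, the inverse injectivity radius and the total absolute curvature of $b_n$ are bounded. We may move a bounded part of a neck into the core. We may also add a unit annulus from deep inside a neck to the core.

Backgrounds exist. For spheres use round metrics, and for tori use flat metrics of systole $2\pi$. In higher genus use the compactness theorem for hyperbolic surfaces (cf. [Hum97]) and make the pinching collars flat.

The next lemma is the usual bubbling construction.

**Lemma 4.1.** There are a background and $r_0>0$ such that every $b_n$-ball of radius $r_0$ has mass less than $\pi$ for the measure $|m_n|\,dA_{g_n}$.

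*Proof.* Start with any background. Let $r_n$ be the least radius of a closed ball of mass at least $\pi$, and let $x_n$ be the centre of such a ball. If $r_n$ stays away from zero, or if there is no such ball, we are done.

Otherwise assume $r_n\to0$, and enlarge the core so that it contains a neighbourhood of $x_n$ of fixed size. Take smoothly converging isothermal coordinates $z$ centred at $x_n$, and fix a small $\delta>0$. Change $b_n$ conformally on $\{|z|\le2\delta\}$ so that:

- it equals $|dz|^2/|z|^2$ for $2r_n\le|z|\le\delta$;
- it is a fixed cap in the coordinate $z/r_n$ for $|z|\le2r_n$.

This is a new background, with one more neck.

The chosen ball now has bounded diameter and lies at bounded distance from the cap. Consider new balls at bounded distance from the cap whose radii tend to zero. They lie in old balls of radius less than $r_n$, so their mass is less than $\pi$.

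Hence, if we repeat the construction, all later centres move infinitely far from this cap. The chosen balls are therefore disjoint, and each has mass at least $\pi$. By (3.5) the process stops. ∎

### 4.2 The conformal factors

Fix such a background and write $g_n=e^{2w_n}b_n$. The function $f_n=w_n+h_n$ satisfies
$$-\Delta f_n\,dA_{b_n}=m_n\,dA_{g_n}-K_{b_n}\,dA_{b_n}.\tag{4.1}$$
The right side has bounded total variation.

**Lemma 4.2.** For each $q<2$ and every $b_n$-ball $B$ of radius one,
$$\int_B|\nabla w_n|^q+\int_Be^{3|w_n-\bar w_n|}\le C(q),$$
where $\bar w_n$ is the mean over $B$.

*Proof.* It suffices to treat balls of a small fixed radius. We use the truncation method of [BBG95]. Let $c$ be a median of $f_n$ on $B$. Test (4.1), on the whole closed surface, with the truncation of $f_n-c$ at height $t$. This gives
$$\int_{\{|f_n-c|<t\}}|\nabla f_n|^2\le Ct .$$

Apply the Sobolev–Poincaré inequality on $B$ to the truncation. It shows that $B\cap\{|f_n-c|\ge t\}$ has measure at most $C(s)t^{-s}$ for every $s\geq1$. Thus
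$$\big|B\cap\{|\nabla f_n|>\lambda\}\big|\le Ct\lambda^{-2}+C(s)t^{-s}.$$
Choose $t$ to be a small power of $\lambda$ and $s$ large. This bounds $\nabla f_n$ in $L^q(B)$. By (3.5), the same holds for $\nabla w_n$.

On a small isothermal disc, the right side of (4.1) has total variation at most $1.1\pi$. Write $f_n-c$ as the potential of this measure plus a harmonic function. The harmonic function is bounded in $L^1$, hence uniformly on a smaller disc. The Brezis–Merle inequality with $\sigma=7/2$ controls the potential, and Trudinger's inequality controls $h_n$. Hölder's inequality then gives the exponent $3$. ∎

On a neck, let $a_n(t)$ be the mean of $w_n$ over the circle $\{t\}\times\mathbb S^1$, and put $J_n=e^{a_n}$. Lemmas 4.2 and 2.2 give the following.

**Corollary 4.3.** On each annulus $[t,t+1]\times\mathbb S^1$ of a neck, the values of $J_n$ are comparable. With respect to $g_n$:

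- its intrinsic diameter is at most $CJ_n(t)$;
- its area is at most $CJ_n(t)^2$;
- its boundary circles are at distance at least $cJ_n(t)$ inside it.

The distance between the two ends of a neck, measured inside the neck, is at most twice the diameter of $\Sigma_n$. Consequently
$$\int_0^{L_n}J_n\le C.\tag{4.2}$$

Likewise, Lemma 2.2 and the diameter bound show that the mean of $w_n$ on each component of the core is bounded from above. We call the component *visible* if this mean converges, and *vanishing* if it tends to $-\infty$. After passing to a subsequence, every component is of one of these types. The $g_n$-diameter and area of any fixed neighbourhood of a vanishing component tend to zero.

## 5 The limit spaces

### 5.1 The shape of the necks

We omit the index $n$ where possible. For a function $\varphi(t)$ supported inside a neck,
$$\frac{Q(\varphi)}{2\pi}=\int\varphi'^2+2\beta a'\varphi\varphi'+\Lambda\rho\,\varphi^2\,dt,\tag{5.1}$$
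where $\rho(t)$ is the mean of $e^{2w}$ over the circle.

By Sturm's oscillation theorem, at most $k$ points divide the neck into intervals on which (5.1) is nonnegative. We add the corresponding annuli to the core, merging those at bounded distance from it or from one another. So we may assume that (5.1) is nonnegative on every neck.

The next lemma excludes cusps. The role of the number $1/4$ in computations of this kind is known from [Cas06, Xu22].

**Lemma 5.1.** Suppose that $J(t_0)\ge c_0>0$ for some $t_0\in[1,L-1]$. Then $J(t)\le Ce^{-c|t-t_0|}$ on the whole neck, with constants $c,C>0$ that depend on $c_0$ but not on $n$.

*Proof.* By symmetry it suffices to consider $t\ge t_0$. Put
$$r(t)=\int_t^LJ,\qquad\tau=-\log r,\qquad z=\log(r/J).$$
Then $dt=e^zd\tau$ and $a=-\tau-z$. Moreover $\tau\to\infty$ as $t\to L$.

Insert $\varphi=e^{z/2}\chi(\tau)$ into (5.1), where $0\le\chi\le1$ has compact support. Since $\varphi^2\le r/J$, Corollary 4.3 and (4.2) bound the last term in (5.1) by a constant. Writing dots for $\tau$-derivatives and using $\int\chi\dot\chi=0$, we obtain
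$$0\le C+\int\dot\chi^2+(1-2\beta)\dot z\chi\dot\chi-\left(\beta-\tfrac14\right)\dot z^2\chi^2-\beta\dot z\chi^2\,d\tau .$$
Since $\beta>\frac14$, the mixed term can be absorbed:
$$\beta\int\dot z\chi^2+\tfrac12\left(\beta-\tfrac14\right)\int\dot z^2\chi^2\le C+C\int\dot\chi^2.\tag{5.2}$$

Let $\tau_0=\tau(t_0)$. By (4.2) and $J(t_0)\ge c_0$, we have $\tau_0-\tau(t_0-1)>\delta$ for a fixed $\delta\in(0,1)$. For $\tau_1>\tau_0$, let $\chi$ equal $1$ on $[\tau_0,\tau_1]$ and decrease linearly to $0$ over a length $\delta$ on either side.

The first integral in (5.2) equals $z(\tau_1)-z(\tau_0)$ plus the contributions of the two transition intervals. By the Cauchy–Schwarz inequality, these contributions are absorbed by the second term, up to a constant. Hence
$$z(\tau_1)\le z(\tau_0)+C\le C'.$$

This means that $-r'=J\ge cr$ for $t\ge t_0$. So $r$ decays exponentially. Finally, $J(t)\le Cr(t-1)$ by Corollary 4.3. ∎

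Call a neck *thin* if $\sup J_n\to0$. Call it *short* if
$$J_n(t)\le C\big(e^{-ct}+e^{-c(L_n-t)}\big).$$

Suppose that a neck is not thin. Along a subsequence, Lemma 5.1 then applies at some point $t_0=t_0(n)$. If $t_0$ stays at bounded distance from an end, the neck is short. Otherwise we add the annulus at $t_0$ to the core and obtain two short necks.

So we may assume that every neck is thin or short. A neck adjacent to a visible component is not thin, hence it is short.

### 5.2 The two-dimensional pieces

The limit of a visible component is conformally a closed surface $T$ with finitely many punctures. By Lemma 4.2, the functions $w_n$ converge on it in $L^1_{\rm loc}$ to a function $w$.

**Lemma 5.2.** The limit $e^{2w}b$, where $b=\lim b_n$, makes $T$ an admissible surface. On the end belonging to a puncture $p$, the circle mean of $w$ has the form $a=\bar f-\bar h$, where $\bar f'(t)\to-\theta_T(p)/2\pi$ and $\bar h'\in L^2$.

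*Proof.* After subtracting constants, $h_n$ converges weakly in $W^{1,2}_{\rm loc}$ to a function $h$ of finite energy. Put $f=w+h$. By (4.1) and Lemma 4.1, $\Delta f$ is a finite measure on the punctured surface, and its atoms have size at most $\pi$.

Consider an end $[0,\infty)\times\mathbb S^1$, and let $\bar f,\bar h$ be the circle means. The derivative $\bar f'$ has bounded variation, so it tends to a limit $-\theta/2\pi$. Also $\bar h'\in L^2$, so $\bar h=O(\sqrt t)$. The adjacent neck is short, so $a(t)\le C-ct$. Therefore $\theta>0$.

In the disc coordinate $\zeta$ with $|\zeta|=e^{-t}$, the conformal factor is $(f+t)-h$. The function $h$ has finite energy and extends to a $W^{1,2}$ function on the disc. By the gradient bound in Lemma 4.2, the mean of $|f|$ over $[t,t+1]\times\mathbb S^1$ is $O(t)$.

So $f+t$ differs from the potential of the finite measure $-\Delta f$ by a multiple of $\log|\zeta|$ and a harmonic function on the disc. Comparing circle means shows that $-\Delta(f+t)$ has the atom $2\pi-\theta$ at the puncture. Thus the factor is admissible, and $\theta=\theta_T(p)$. ∎

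We now construct $X$ from the following pieces:

- the surfaces $T_i$ given by the visible components;
- one point for each vanishing component;
- one interval for each neck.

The interval of a short neck has length zero. The interval of a thin neck has as its length the limit of the distance between the two ends inside the neck. Glue the endpoints of each interval to the corresponding punctures or points. Let $F$ consist of the images of all these endpoints and points.

**Proposition 5.3.** The surfaces $\Sigma_n$ converge to $X$, and statement 1) of Theorem 1.2 holds.

*Proof.* Cut every neck at distance $R$ from both of its ends, and give each resulting piece its intrinsic metric. Below, $\delta(R)$ denotes a quantity that tends to zero as $R\to\infty$. By Corollary 4.3, for large $n$ each cutting circle has diameter at most $\delta(R)$ in both adjacent pieces.

The pieces containing vanishing components shrink to points. The middle part of a short neck has diameter and area at most $\delta(R)$.

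In the middle part of a thin neck, take a shortest path between its two ends. It meets every circle, so every point lies within $C\sup J_n$ of it. Hence this piece converges to the corresponding interval. Its area is at most $C\sup J_n\int J_n$, which tends to zero.

The piece containing a visible component is identified with a fixed compact surface $U_i^R\subset T_i$. On it we compare $w_n$ with the smoothings $w_s$ of Section 2.3, written relative to the same background metric. Since $b_n\to b$ smoothly, Lemma 2.2 applies. It shows that their length metrics on $U_i^R$, and their areas, have the same limits.

This limit metric differs from $d_w$ by at most $\delta(R)$. Indeed, a passage through a disc of $T_i\setminus U_i^R$ can be replaced by a path in $U_i^R$ of length at most $\delta(R)$. These discs also have diameter and area at most $\delta(R)$ in $T_i$.

Finally, at a cost of $\delta(R)$ per circle, any path in $\Sigma_n$ can be changed so that it crosses each cutting circle at most once. There are finitely many circles. So the comparisons of the pieces combine to a correspondence between $\Sigma_n$ and $X$ of distortion at most $\delta(R)+o(1)$. It extends the embeddings of the $U_i^R$. Let $n\to\infty$ and then $R\to\infty$. ∎

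### 5.3 The cost of a singular point

Remove the pieces $U_i^R$ from $\Sigma_n$. Cut each thin neck of positive limit length along the circle that halves $\int J_n$. What remains consists of compact surfaces $N_p$, one for each $p\in F$. The boundary circles of $N_p$ correspond to the branches of $X$ at $p$.

Let $\gamma(p)$ be the genus of $N_p$. This gives statement 2) of Theorem 1.2, and
$$\kappa(p)=\theta(p)-2\pi\chi(N_p),\qquad\operatorname{area}(N_p)\le\delta(R)+o(1).$$

The following lemma is the counterpart of Dott's estimate at singular points [Dot25, Section 4.2]. We average the rotation of the boundary curves over long annuli. This makes the rough part $\Delta h$ of the curvature negligible, and it produces a test function at the same time.

**Lemma 5.4.** Let $\varepsilon>0$. For large $R$, and then for large $n$, each $N_p$ supports a Lipschitz function $0\le\varphi_p\le1$ with
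$$Q(\varphi_p)\le-\beta\kappa(p)+\varepsilon .$$

We first explain how this completes the proof of Theorem 1.2. The functions $\varphi_p$ have disjoint supports. So (3.4) gives
$$\beta\sum_{p\in F}\max\{\kappa(p),0\}\le\limsup_{n\to\infty}\int W_n .$$
By (3.2), this is the second inequality in 3).

Next, on each $T_i$ take a finite-dimensional space of smooth functions vanishing near $F$ on which $Q$ is negative definite. For large $R$ these functions are supported in $U_i^R$. On them the forms of $\Sigma_n$ converge to the form of $T_i$, because $b_n\to b$ smoothly while $w_n\to w$ and $e^{2w_n}\to e^{2w}$ in $L^1$.

Add the functions $\varphi_p$ with $\kappa(p)>0$. For small $\varepsilon$ and large $n$ we obtain a space on which the form of $\Sigma_n$ is negative definite. This proves the first inequality in 3).

*Proof of Lemma 5.4.* For each boundary circle of $N_p$ we choose an annulus of $b_n$-length $R$ in the neck leading to it. We call this annulus a *window*. Let $\varphi_p$ equal $1$ on the part of $N_p$ enclosed by the windows. Let it decrease linearly to $0$ across each window, and vanish beyond.

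Orient the coordinate $t$ on each window outward. The total geodesic curvature of the circle at height $t$ is $2\pi a_n'(t)$. Apply the Gauss–Bonnet formula to the superlevel sets of $\varphi_p^2$ and integrate over the levels. This gives
$$Q(\varphi_p)=\frac{2\pi\deg(p)}R+2\pi\beta\Big(\chi(N_p)-\sum_{\text{windows}}s\Big)+\Lambda\int\varphi_p^2,\qquad s:=\int a_n'\,\big|(\varphi_p^2)'\big|\,dt .$$
The weight $|(\varphi_p^2)'|$ is a probability density on the window, bounded by $2/R$. The first and last terms are small for large $R$ and $n$. It remains to choose the windows so that the slopes $s$ are large enough.

*A two-dimensional branch.* Let its total angle be $\theta$. Take the window between the distances $R$ and $2R$ from the visible component. By Lemma 4.2, $a_n\to a$ locally uniformly, so $s$ converges to the same expression for $a$.

In Lemma 5.2, the term $\bar h'$ contributes $O(R^{-1/2})$. The outward direction is opposite to the direction used there. Hence $\lim_n s\to\theta/2\pi$ as $R\to\infty$.

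*A one-dimensional branch.* Let $\eta>0$. We claim that for large $n$ some window has $s\ge-\eta$. The part $[0,t_n]$ of the neck that lies in $N_p$ satisfies $\int_0^{t_n}J_n\ge c>0$, since the limit length is positive.

The slope of the window $[t,t+R]$ is the derivative at $t$ of a moving average of $a_n$. This average differs from $a_n$ by at most $C(R)$. If all windows had $s<-\eta$, then $J_n$ would decay exponentially on $[0,t_n]$. We would get
$$\int_0^{t_n}J_n\le C(R,\eta)\,J_n(0)\to0,$$
a contradiction.

With these choices, $2\pi\sum s$ is at least $\theta(p)$ up to an arbitrarily small error. The lemma follows. ∎

### 5.4 Proof of Corollary 1.3

Every subsequence has a further subsequence as in Theorem 1.2, so it suffices to consider such sequences.

We begin with 2). If $k=0$, then $\kappa\le0$ on $F$. Assume that $X$ is not a point. Total angles are positive, so every $p\in F$ has $\gamma(p)=0$. Moreover, either $\deg(p)=1$, or $p$ has exactly two branches and both are one-dimensional.

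Thus $X$ is an interval, a circle or a single admissible surface. In the last case every $N_p$ is a disc of small diameter. The embeddings from Proposition 5.3 then extend to homeomorphisms of small distortion.

For 1), a configuration that is a closed 2-manifold consists of a single surface $(T,d_w)$ without identifications. Let $\Psi$ be an isometry from $(T,d_w)$ onto a Riemannian manifold $(M,g)$. We show that $\Psi$ is conformal and that $\Psi^*g=e^{2w}b$.

The gradients of the functions $d_w(x,\cdot)$ are bounded by $e^w\in L^\sigma$, where $\sigma>2$. So $\Psi$ belongs to $W^{1,\sigma}$ and is differentiable almost everywhere.

Work in an isothermal coordinate, and let $x$ be a Lebesgue point of $w$, $|\nabla w|^q$ and $e^{\sigma w}$. As $r\to0$, the functions $w(x+r\,\cdot)-w(x)$ tend to zero in $L^1_{\rm loc}$ and satisfy the bounds of Lemma 2.2. That lemma, applied to their smoothings, gives
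$$d_w(x,x+r\xi)/r\to e^{w(x)}|\xi|_b .$$

So $d\Psi$ is almost everywhere a similarity of ratio $e^w$. Its Jacobian has a fixed sign, since $\Psi$ is a homeomorphism. By Weyl's lemma, $\Psi$ is conformal and $\Psi^*g=e^{2w}b$. Finite sets have zero capacity, hence $\operatorname{ind}(M)=\operatorname{ind}(T\setminus F)\le k$. ∎

## 6 A converse for index zero

This section proves Theorem 1.4. Let $\Lambda=0$.

A surface of index zero satisfies $0\le Q(1)=2\pi\beta\chi$, so it is a sphere or a torus. On a torus, $Q(1)=0$ makes the constant function a first eigenfunction, and so $K=0$. Compact limits of flat tori are flat tori, circles and points.

By Corollary 1.3 and Theorem 1.2, a limit of spheres is a point, an interval or an admissible sphere $T$. In the last case, $Q\ge0$ on functions vanishing near $F$, and $\theta_T(p)\le2\pi$ for all $p\in F$.

We extend the inequality to an arbitrary smooth $\varphi$. Take smooth logarithmic cutoffs $0\le\eta_j\le1$ that vanish near $F$ and tend to $1$, both in $W^{1,2}$ and pointwise off $F$. The curvature of $T$ is the sum of a finite measure and an element of $W^{-1,2}$. Therefore
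$$0\le\lim_{j\to\infty}Q(\eta_j\varphi)=Q(\varphi)-\beta\sum_{p\in F}\big(2\pi-\theta_T(p)\big)\varphi(p)^2\le Q(\varphi).$$
So every limit is on the list.

Conversely, flat tori have index zero, and points and circles are limits of flat tori. Intervals are limits of smooth convex surfaces, which have index zero as well.

Finally, let $T$ be an admissible sphere with $Q\ge0$. We may take $b$ to be round. The heat flow $w_s$ is an average of rotated copies of $w$. The form
$$Q(\varphi)=\int|\nabla\varphi|^2\,dA_b+\beta\,\langle1-\Delta w,\varphi^2\rangle$$
is affine in $w$, and its nonnegativity is preserved by rotations. Hence each smooth metric $e^{2w_s}b$ has index zero. By the definition of $d_w$, these metrics converge uniformly to $T$. ∎
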